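\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal sparsification of the graph $p$-Laplacian]{Optimal spectral sparsification of the generalized graph $p$-Laplacian}
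\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $p>2$, every weighted graph on $N$ nodes has a reweighted subgraph with $O_p(N/\varepsilon^p)$ edges on which the $p$-energy of every function is preserved up to a factor $1\pm\varepsilon$. The same subgraph preserves the whole variational spectrum of the generalized $q$-Laplacian, for all $q\le p$ and all nonnegative potentials at once. A matching lower bound holds on the complete graph. This gives the nonlinear counterpart of the theorem of Batson, Spielman and Srivastava, with the optimal dependence on both $N$ and $\varepsilon$. The main step is a bound on the volume of the set of edge lengths that a graph can realize in $\ell_p$.
\end{abstract}

\maketitle

\section{Introduction}

Bencz\'ur and Karger \cite{BK} discovered that all the cuts of a graph on $N$ nodes can be reproduced, with relative error $\varepsilon$, by a reweighted subgraph with $O(N\log N/\varepsilon^2)$ edges. Spielman and Teng \cite{ST} asked the subgraph to reproduce the quadratic form of the Laplacian, and hence its spectrum. After the work of Spielman and Srivastava \cite{SS}, the number of edges needed for this was settled by Batson, Spielman and Srivastava \cite{BSS}: for any edge weights $\omega$ there are weights $\omega'$, supported on $O(N/\varepsilon^2)$ edges, such that
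\begin{equation}\label{eq:intro}
\Big|\sum_{uv\in E}(\omega'_{uv}-\omega_{uv})\,|f(u)-f(v)|^p\Big|
\le\varepsilon\sum_{uv\in E}\omega_{uv}|f(u)-f(v)|^p
\qquad\forall f:V\to\R
\end{equation}
holds with $p=2$. Thus, to any fixed accuracy, every Laplacian spectrum already occurs on a graph of bounded average degree.

For $p\ne2$, the sum in \eqref{eq:intro} is the energy of the graph $p$-Laplacian. The variational eigenvalues of this operator are tied to the higher-order Cheeger constants as $p\to1$ and to the packing radii of the graph as $p\to\infty$. The operator is used in clustering and in semi-supervised learning, and we refer to \cite{BH,TH} and to the survey \cite{DTZ}. Its spectral theory is very sensitive to the number of edges. Deidda, Putti and Tudisco \cite{DPT} proved that on a forest there are no eigenvalues other than the variational ones, and obtained nodal domain bounds on general graphs by removing edges while keeping one eigenpair fixed. On general graphs, on the other hand, the number of eigenvalues can be exponentially large \cite{Colbrook}. Nonlinear spectral sparsification is one of the applications envisaged in \cite{DPT}. The basic question there is how many edges can be removed while all the variational eigenvalues stay nearly fixed.

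The answer is known for $p<2$. By Schoenberg's theorem \cite{Schoenberg}, $|a-b|^p$ is then a squared Hilbert distance on the real line, so the weights of \cite{BSS} satisfy \eqref{eq:intro} for these exponents too. No such reduction exists for $p>2$. If one regards the gradients as an arbitrary subspace of $\ell_p(E)$, then sampling by Lewis weights \cite{BLM,CP} retains about $N^{p/2}\log N$ edges, which says nothing when $p\ge4$. The power $N^{p/2}$ cannot be improved for general subspaces \cite{BDGJN}. Graph spanners retain few edges, but with a distortion that grows with $N$ \cite{ABKS}. Sampling combined with expander decompositions, in the manner of \cite{ST}, is a natural route to bounds of order $N(\log N)^{O_p(1)}$, and we claim no novelty for bounds of that order. Independent sampling cannot reach linear size, even on the complete graph, and the barrier method of \cite{BSS} depends on rank-one update formulas for matrices.

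In this paper we determine the optimal number of edges for every $p>2$. We prove that \eqref{eq:intro} can always be achieved with
\begin{equation*}
C_p\,\frac{N}{\varepsilon^p}
\end{equation*}
edges, and that on the complete graph this is best possible up to the constant, as long as $\varepsilon^{-p}\le N$. To our knowledge, a bound linear in $N$ was not previously available for any $p>2$, whatever the dependence on $\varepsilon$.

We remove a quarter of the edges at a time, by solving a convex program with a random objective. This succeeds provided that the edge lengths which the graph can realize in $\ell_p$ fill a set of small volume. We bound that volume by showing that at least half of the edge lengths of a Lipschitz map into $\ell_p$, in any dimension, can be described to accuracy $\varepsilon$ with $O_p(\varepsilon^{-p})$ bits per node. For $p>2$ this cannot be done by describing the image of each node on its own, because $\ell_p$ has no sketches of bounded size \cite{AKR}. We use instead a hierarchy of centers in the graph. The higher a center lies, the longer its description, and the number of centers decreases fast enough to pay for this.

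Several of the tools are borrowed. Partial colorings obtained from volume estimates go back to Gluskin \cite{Gluskin} and Giannopoulos \cite{Giannopoulos}, and the random linear objective to Eldan and Singh \cite{ES}. Reis and Rothvoss applied partial colorings to quadratic sparsification \cite{RR}, and later a volume argument to $\ell_1$ \cite{RR1}. Our hierarchy uses the random partitions of C\u{a}linescu, Karloff and Rabani \cite{CKR}, and storing displacements along a tree is a device from metric compression \cite{IW}. The descriptions combine Andoni's exponential rescaling \cite{Andoni}, the count sketch of Charikar, Chen and Farach-Colton \cite{CCF}, and multilevel Monte Carlo averaging \cite{Giles}. All of these are proved below in the form in which we need them.

Section \ref{sec:notation} fixes the notation and Section \ref{sec:main} states the results. In Section \ref{sec:metric} we build the hierarchy of centers, and in Section \ref{sec:descr} we use it to describe edge lengths at a single scale. Section \ref{sec:volume} combines the scales into the volume bound. The sparsifiers are constructed in Section \ref{sec:removal}, and their optimality is proved in Section \ref{sec:complete}.

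\section{Notation}\label{sec:notation}

Throughout, $\Gc=(V,E)$ is a finite simple graph with $N$ nodes, not necessarily connected, with positive edge weights $\omega$ and positive node weights $\varrho$. For $p\ge1$, the $p$-energy of $f:V\to\R$ is
\begin{equation*}
\Ec_{p,\omega}(f):=\sum_{uv\in E}\omega_{uv}|f(u)-f(v)|^p .
\end{equation*}
For $p>1$ and a potential $\kappa:V\to\R$, the generalized $p$-Laplacian is
\begin{equation*}
(\Hc_pf)(u):=\sum_{v\sim u}\omega_{uv}\,\phi_p\big(f(u)-f(v)\big)+\kappa_u\,\phi_p\big(f(u)\big),
\qquad \phi_p(x):=|x|^{p-2}x,
\end{equation*}
and its eigenvalue equation is $\Hc_pf=\lambda\varrho\,\phi_p(f)$.

\begin{definition}[Sparsifiers]
A $(p,\varepsilon)$-sparsifier of $(\Gc,\omega)$ is a function $\omega':E\to[0,\infty)$ such that
\begin{equation*}
(1-\varepsilon)\,\Ec_{p,\omega}(f)\le\Ec_{p,\omega'}(f)\le(1+\varepsilon)\,\Ec_{p,\omega}(f)
\qquad\forall f:V\to\R .
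\end{equation*}
Its size is the number of edges on which $\omega'$ is nonzero.
\end{definition}

We write $\ell_p^r$ for $\R^r$ with the norm $\|\cdot\|_p$. The \emph{cone of edge energies} is
\begin{equation*}
\Cc_p(E):=\Big\{\big(\|F(u)-F(v)\|_p^p\big)_{uv\in E}\;:\;r\ge1,\ F:V\to\ell_p^r\Big\}\subseteq\R^E .
\end{equation*}
It is the convex cone generated by the vectors $(|f(u)-f(v)|^p)_{uv\in E}$ with $f:V\to\R$. It is closed, because the generators whose entries sum to one form a compact set.

The symbol $\vol$ denotes Lebesgue measure in the ambient coordinate space. In Sections \ref{sec:metric}--\ref{sec:removal} the exponent $p>2$ is fixed, and $C$ denotes a positive constant that depends only on $p$ and may change from line to line.

\section{Variational spectrum and main results}\label{sec:main}

The eigenvalues of $\Hc_p$ are the critical values of
\begin{equation*}
\Rc_{\Hc_p}(f):=\frac{\Ec_{p,\omega}(f)+\sum_{u}\kappa_u|f(u)|^p}{\sum_u\varrho_u|f(u)|^p}.
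\end{equation*}
The Krasnoselskii genus of a compact symmetric set $A\subseteq\R^V\setminus\{0\}$ is the least $k$ for which there is an odd continuous map $A\to\R^k\setminus\{0\}$. If $\mathcal F_k$ is the family of such sets with genus at least $k$, the variational eigenvalues are
\begin{equation}\label{eq:minmax}
\lambda_k(\Hc_p):=\inf_{A\in\mathcal F_k}\ \max_{f\in A}\ \Rc_{\Hc_p}(f),\qquad k=1,\dots,N.
\end{equation}
We use the same formula for $p=1$.

\subsection{Main results}
Our first theorem gives sparsifiers of linear size.

\begin{theorem}\label{thm:sparsifier}
For every $p>2$ there is a constant $C_p$ with the following property. For every weighted graph $(\Gc,\omega)$ with $N$ nodes and every $\varepsilon\in(0,1)$, there is a $(p,\varepsilon)$-sparsifier $\omega'$ of size at most
\begin{equation*}
C_p\,N\,\varepsilon^{-p}.
\end{equation*}
The same $\omega'$ is a $(q,\varepsilon)$-sparsifier for every $q\in[1,p]$.
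\end{theorem}

The weights $\omega'$ do not depend on $\varrho$ or $\kappa$. One sparse graph therefore serves for a whole family of eigenvalue problems.

\begin{corollary}\label{cor:spectrum}
Let $\omega'$ be as in Theorem \ref{thm:sparsifier}. Given $q\in[1,p]$, $\varrho$ and $\kappa$, let $\Hc_q$ and $\Hc'_q$ be the generalized $q$-Laplacians with edge weights $\omega$ and $\omega'$, and put $\kappa_*=\min_u\kappa_u/\varrho_u$. Then
\begin{equation*}
\big|\lambda_k(\Hc'_q)-\lambda_k(\Hc_q)\big|\le\varepsilon\,\big(\lambda_k(\Hc_q)-\kappa_*\big),
\qquad k=1,\dots,N .
\end{equation*}
In particular, if $\kappa\ge0$, every variational eigenvalue is preserved up to a factor $1\pm\varepsilon$.
\end{corollary}

Taking indicator functions for $f$, one sees that all cuts, and hence all higher-order Cheeger constants, are preserved too. The next theorem shows that the size in Theorem \ref{thm:sparsifier} is optimal whenever it is below the trivial bound $N^2$.

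\begin{theorem}\label{thm:lower}
Let $p>2$, $N\ge2$ and $0<\varepsilon\le1/4$. Every $(p,\varepsilon)$-sparsifier of the complete graph on $N$ nodes with equal weights has size at least
\begin{equation*}
\frac N2\,\min\Big\{\frac{N-1}{2},\ \big(4(2^p+1)\,\varepsilon\big)^{-p}\Big\}.
\end{equation*}
\end{theorem}

Theorem \ref{thm:sparsifier} is deduced from the following geometric statement. It says that, on a graph of large average degree, very few assignments of lengths to the edges can be realized in $\ell_p$.

\begin{theorem}\label{thm:volume}
For every $p>2$ there is a constant $C_0=C_0(p)$ such that, for every graph with $N$ nodes and $m\ge1$ edges and all numbers $\ell_e>0$, $e\in E$,
\begin{equation*}
\vol\big\{x\in[0,1]^E:\ (\ell_e^p\,x_e)_{e\in E}\in\Cc_p(E)\big\}
\le\Big(C_0\,(N/m)^{1/p}\Big)^m .
\end{equation*}
\end{theorem}

Let us compare these results with the linear case. For $1\le p\le2$ the optimal size is of order $N\varepsilon^{-2}$. The upper bound is that of \cite{BSS}, and the lower bound holds already for cuts \cite{ACKQWZ,CKST}. Hence, for every $1\le p<\infty$, small $\varepsilon$ and large $N$, the worst-case size of a $(p,\varepsilon)$-sparsifier is of order
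\begin{equation*}
N\,\varepsilon^{-\max\{2,p\}} .
\end{equation*}
Beyond $p=2$ the nonlinearity thus affects the dependence on the accuracy, but not the dependence on the number of nodes. This is in contrast with general subspaces of $\ell_p$. Theorem \ref{thm:lower} also shows that a $(2,\varepsilon)$-sparsifier of the complete graph of optimal size has an error at least of order $\varepsilon^{2/p}$ for the $p$-energy.

Unlike the theorem of \cite{BSS}, Theorem \ref{thm:sparsifier} is only an existence result, and we do not claim a polynomial-time construction. We have not tried to optimize $C_p$.

\section{Preliminary properties of finite metric spaces}\label{sec:metric}

In this section and the next, $d$ is an arbitrary metric on $V$. We construct two systems of centers. The first handles the distances smaller than the length of a given edge, and the second handles the larger ones.

\subsection{Nets}
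Put $V_s=V$ for all $s\in\Z$ such that $2^s$ is smaller than the least distance between two nodes. Inductively, let $V_{s+1}$ be a maximal subset of $V_s$ whose points are at mutual distance greater than $2^{s+1}$. For large $s$, the set $V_s$ consists of a single node, to which we give the height $+\infty$. Every other node $w$ lies in $V_s\setminus V_{s+1}$ for exactly one $s$, which we call its \emph{height} $h(w)$. By maximality we can choose a \emph{parent} $w^+\in V_{h(w)+1}$ with
\begin{equation*}
d(w,w^+)\le2^{h(w)+1}.
\end{equation*}
Heights increase strictly along the sequence $w,w^+,w^{++},\dots$. If $a_s(w)$ is the first term of this sequence that lies in $V_s$, it follows that
\begin{equation}\label{eq:ancestor}
d\big(w,a_s(w)\big)\le2^{s+1}.
\end{equation}
Let $W_s$ be the set of points of $V_s$ that have another point of $V_s$ within distance $5\cdot2^s$. We measure the size of $V$ at scale $2^s$ by
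\begin{equation}\label{eq:mu}
\mu_s:=|W_s|+\sum_{w:\,h(w)<s}2^{h(w)-s}.
\end{equation}
If $u\ne v$ and $d(u,v)\le2^s$, then by \eqref{eq:ancestor} either $a_s(u)=a_s(v)$, or both of these points lie in $W_s$. In either case $\mu_s>0$.

\begin{lemma}\label{lem:nets}
We have $\sum_{s\in\Z}\mu_s\le9N$.
\end{lemma}

\begin{proof}
The points of $V_{s+4}$ are more than $16\cdot2^s$ apart. Assign to each point of $W_s\cap V_{s+4}$ another point of $V_s$ within distance $5\cdot2^s$. This assignment is injective and takes values outside $V_{s+4}$. Hence $|W_s|\le2|V_s\setminus V_{s+4}|$. A node belongs to $V_s\setminus V_{s+4}$ for at most four values of $s$, so $\sum_s|W_s|\le8N$. Finally, each node contributes a total of at most one to the sums in \eqref{eq:mu}, as $s$ ranges over $\Z$.
\end{proof}

\subsection{A hierarchy with few centers}
The nets $V_s$ may shrink too slowly for our purposes. We now show that a much faster decay can be enforced by giving up half of the edges. Put $K_{j+1}=K_j^2$ for $j\ge0$, where $K_0\ge32$ depends only on $p$ and is so large that
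\begin{equation}\label{eq:K}
\sum_{j\ge0}\frac{4\big(1+(6p+4)\log K_j\big)}{K_j}\le\frac18 .
\end{equation}

\begin{lemma}\label{lem:hierarchy}
Let $E'$ be a nonempty set of edges $uv$ with $d(u,v)\le1$. There are a subset $E''\subseteq E'$ with $|E''|\ge|E'|/2$, sets $W_0=U_0\supseteq U_1\supseteq\cdots$ and maps $\pi_j:U_j\to U_j$ with the following properties.
\begin{enumerate}
\item $\sum_{j\ge0}K_j^{3p+1}|U_j|\le C|W_0|$.
\item $d(a,\pi_j(a))\le K_{j+1}/4$ for all $a\in U_j$.
\item For every $e=uv\in E''$ there is an integer $j(e)\ge0$ such that the recursion
\begin{equation*}
u_0=a_0(u),\quad v_0=a_0(v),\quad u_{j+1}=\pi_j(u_j),\quad v_{j+1}=\pi_j(v_j)
\end{equation*}
gives $u_j,v_j\in U_j$ and $d(u_j,v_j)\le K_j$ for $j<j(e)$, and $u_{j(e)}=v_{j(e)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue at random. Given $U_j$, give its points independent uniform times in $[0,1]$. Let $U_{j+1}$ consist of the points with time at most $q_j:=K_{j+1}^{-3p-2}$. Choose independently a radius $\rho$, uniform in $[0,K_{j+1}/4]$. Let $\pi_j(a)$ be the earliest point of the ball $B_a:=\{w\in U_j:d(w,a)\le\rho\}$. Then (2) holds.

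Fix $a,b\in U_j$ with $d(a,b)\le K_j$. We say that this pair is \emph{lost} if $\pi_j(a)\ne\pi_j(b)$ and at least one of these two points is outside $U_{j+1}$. We bound the probability of this event, using that $\rho$ falls in a given interval of length $K_j$ with probability at most $4/K_j$. Suppose the pair is lost, and let $w$ be the earliest point of $B_a\cup B_b$. It belongs to exactly one of the two balls.

If $w\in U_{j+1}$, then exactly one of the balls meets $U_{j+1}$. So $\rho$ lies between $d(a,U_{j+1})$ and $d(b,U_{j+1})$, which has probability at most $4/K_j$.

To treat the case $w\notin U_{j+1}$, list $U_j$ as $w_1,w_2,\dots$ in increasing order of $\delta_i:=\min\{d(w_i,a),d(w_i,b)\}$. If $w=w_i$, then $\delta_i\le\rho<\delta_i+K_j$. Moreover, $w_i$ is the earliest of $w_1,\dots,w_i$, and its time exceeds $q_j$. The condition on $\rho$ and the condition on the times are independent, and the latter has probability $(1-q_j)^i/i$. Altogether, the pair is lost with probability at most
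\begin{equation*}
\frac4{K_j}\Big(1+\sum_{i\ge1}\frac{(1-q_j)^i}{i}\Big)=\frac{4\big(1+(6p+4)\log K_j\big)}{K_j}.
\end{equation*}

Now let $uv\in E'$. If $u_0\ne v_0$, then $u_0,v_0\in U_0$ and $d(u_0,v_0)\le5\le K_0$. Run the recursion in (3) until the two points coincide or their pair is lost. The bound on the distance is maintained, since $K_j+K_{j+1}/2\le K_{j+1}$. Let $E''$ be the set of edges whose pair is never lost. Conditioning on the earlier rounds and using \eqref{eq:K}, we get $\Ex|E'\setminus E''|\le|E'|/8$. Also,
\begin{equation*}
\Ex\sum_{j\ge1}K_j^{3p+1}|U_j|\le|W_0|\sum_{j\ge1}K_j^{-1}\le|W_0|/4 .
\end{equation*}
By Markov's inequality, there is an outcome with $|E''|\ge|E'|/2$ and with $\sum_{j\ge1}K_j^{3p+1}|U_j|\le|W_0|$. This gives (1). It also forces $U_j$ to be empty for large $j$, so the recursion terminates for every edge of $E''$.
\end{proof}

\section{Short descriptions of edge lengths}\label{sec:descr}

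This section is devoted to the following single-scale version of Theorem \ref{thm:volume}.

\begin{proposition}\label{prop:onescale}
Let $s\in\Z$ and let $E'$ be a nonempty set of edges $uv$ with $d(u,v)\le2^s$. There is a subset $E''\subseteq E'$, of cardinality $k\ge|E'|/2$, such that the compact set
\begin{equation*}
\Yc:=\Big\{\big(2^{-sp}\|F(u)-F(v)\|_p^p\big)_{uv\in E''}\;:\;r\ge1,\ F:(V,d)\to\ell_p^r\text{ is $1$-Lipschitz}\Big\}
\end{equation*}
satisfies $\vol(\Yc)\le\big(C(\mu_s/k)^{1/p}\big)^k$.
\end{proposition}

Dividing $d$ and $F$ by $2^s$ only shifts the indices of the nets, so we assume that $s=0$. We fix $E''$, $U_j$ and $\pi_j$ as in Lemma \ref{lem:hierarchy}. These objects do not depend on $F$.

\subsection{Splitting an edge into pieces}
Let $F:V\to\ell_p^r$ be $1$-Lipschitz. Its \emph{coarse pieces} and \emph{fine pieces} are the vectors
\begin{align*}
z_{j,a}&:=F(a)-F(\pi_j(a)),& \|z_{j,a}\|_p&\le K_j^2,&& j\ge0,\ a\in U_j,\\
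y_w&:=F(w)-F(w^+),& \|y_w\|_p&\le2^{1-t},&& h(w)=-t,\ t\ge1 .
\end{align*}
For $e=uv\in E''$, put $T_j=F(u_j)-F(v_j)$ if $j<j(e)$, and $T_j=0$ otherwise. Then $\|T_j\|_p\le K_j$ and
\begin{align}
T_j&=T_{j+1}+z_{j,u_j}-z_{j,v_j}\qquad(j<j(e)),\label{eq:T}\\
D_e:=F(u)-F(v)&=T_0+\sum\pm y_w .\label{eq:D}
\end{align}
The last sum runs along the chains of parents from $u$ to $u_0$ and from $v$ to $v_0$. It has at most two terms of each negative height.

\subsection{Lists and tables}
Let $\xi_1,\dots,\xi_r$ be independent exponential variables of mean one. For $z\in\R^r$ define $\hat z\in\R^r$ by $\hat z_i:=z_i\,\xi_i^{-1/p}$. The properties of this random linear map are collected in Lemma \ref{lem:exp}. Let $\chi(\tau):=\min\{\max\{\tau-1,0\},1\}$ and
\begin{equation*}
Y_e:=\chi\big(\|\hat D_e\|_\infty\big).
\end{equation*}
By Lemma \ref{lem:exp}(1),
\begin{equation}\label{eq:g}
\Ex\,Y_e=g\big(\|D_e\|_p^p\big),\qquad g(x):=\int_1^2\big(1-\exp(-x/\tau^p)\big)\,d\tau ,
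\end{equation}
and $g'\ge2^{-p}\exp(-1)$ on $[0,1]$.

We want to approximate the numbers $Y_e$ from short summaries of the pieces. The length of a summary must not depend on $r$, so we cannot refer to a coordinate by its index. Instead, we give each coordinate $i$ a \emph{label} $\sigma_i$, which is an infinite sequence of fair random bits. All these bits are independent of each other and of $\xi$. For $L\ge0$, define the linear map $\Pi_L:\R^r\to\R^{\{0,1\}^L}$ by
\begin{equation*}
(\Pi_Lx)(\tau):=\sum_{i:\ \sigma_i\text{ begins with }\tau}x_i .
\end{equation*}
If $L\le L'$, then $\Pi_Lx$ is obtained from $\Pi_{L'}x$ by adding up the entries whose indices have the same first $L$ bits. We call this operation \emph{folding}. It requires no knowledge of the labels.

For $\theta>0$, let $[x]_\theta$ be obtained from a vector $x$ by rounding each entry toward zero to a multiple of $\theta$. We use two kinds of summaries of a vector $z\in\R^r$.
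\begin{itemize}
\item The \emph{list} of $z$ with parameters $(\theta,L)$ is the vector $\Pi_L[\hat z]_\theta$.
\item Let $b\ge\max\{\|z\|_p,\theta\}$, and let $L$ be the least integer with $2^L\ge(b/\theta)^p$. Put $\epsilon_i=(-1)^{\sigma_i(L+1)}$. The \emph{table} of $z$ with parameters $(\theta,b)$ is the image under $\Pi_L$ of the vector $(\epsilon_i[\hat z_i]_\theta)_i$. Its \emph{reading} at $i$ is $\epsilon_i$ times the entry indexed by the first $L$ bits of $\sigma_i$. It can be computed from the table and the first $L+1$ bits of $\sigma_i$.
\end{itemize}

\begin{lemma}\label{lem:summaries}
Given their parameters, lists and tables can be written as self-delimiting binary strings, by a rule independent of $r$, so that:
\begin{enumerate}
\item the list has expected length at most $C\big(1+(L+1)(\|z\|_p/\theta)^p\big)$;
\item the table has expected length at most $C(b/\theta)^p$.
\end{enumerate}
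Moreover, the reading $\tilde z_i$ of the table at $i$ satisfies
\begin{equation}\label{eq:reading}
\Ex\big[(\tilde z_i-\hat z_i)^2\,\big|\,\xi_i\big]\le C\theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $x=[\hat z]_\theta$. The numbers $x_i/\theta$ are integers, so Lemma \ref{lem:exp}(3) gives
\begin{equation}\label{eq:mass}
\Ex\sum_i|x_i|/\theta\le\Ex\sum_ix_i^2/\theta^2\le C(\|z\|_p/\theta)^p .
\end{equation}
An entry $a\theta$, with $a\in\Z$, is written in unary with $|a|+2$ bits. For a list, we write each nonzero entry, preceded by a flag bit and by its index, and we add a final flag bit. This takes at most $1+(L+4)\sum_i|x_i|/\theta$ bits. For a table, we write all $2^L\le2(b/\theta)^p$ entries in order. This takes at most $2^{L+1}+\sum_i|x_i|/\theta$ bits. Hence (1) and (2) follow from \eqref{eq:mass}.

Given $\xi$ and $\sigma_i$, the difference $\tilde z_i-x_i$ is a sum over $i'\ne i$ of independent centered variables with variances $2^{-L}x_{i'}^2$. Since $x_{i'}$ is independent of $\xi_i$, \eqref{eq:mass} gives $\Ex[(\tilde z_i-x_i)^2\,|\,\xi_i]\le C2^{-L}\theta^2(b/\theta)^p\le C\theta^2$. As $|x_i-\hat z_i|\le\theta$, this proves \eqref{eq:reading}.
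\end{proof}

\subsection{Recovering an edge from the summaries}
The next lemma is the central step. Lists are used to find the labels of the large coordinates of $\hat D_e$, and tables are then used to read off their values.

\begin{lemma}\label{lem:decode}
For every integer $n\ge1$ there is a map $\Psi_n$ from finite binary strings to $[0,1]^{E''}$, independent of $F$ and $r$, with the following property. For every $1$-Lipschitz map $F:V\to\ell_p^r$ there is a self-delimiting string $\mathbf w_n$, determined by $F$, $\xi$ and the labels, of expected length at most $C\mu_0\,2^{np}$, such that
\begin{equation*}
\Ex\,\big|\Psi_n(\mathbf w_n)_e-Y_e\big|^2\le C\,4^{-n}\qquad\forall e\in E''.
\end{equation*}
\end{lemma}

\begin{proof}
Put
\begin{equation*}
\eta=2^{-n},\qquad\theta_j=1/K_j,\qquad\bar\theta=1/(16n),\qquad
L_j=\big\lceil(12p+2)\log_2(K_j/\eta)\big\rceil .
\end{equation*}
Let $J$ be the least index with $K_J\ge1/\eta$. Then $K_J\le\max\{K_0,\eta^{-2}\}$.

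\smallskip
\emph{Step 1: the string.} The string $\mathbf w_n$ consists of the following summaries, in a fixed order.
\begin{itemize}
\item For each coarse piece $z_{j,a}$, the list with parameters $(\theta_j,L_j)$. If $j<J$, also the table with parameters $(2^{-j}\eta,K_j^2)$.
\item For each fine piece $y_w$ with $h(w)=-t$ and $1\le t\le n$, the list with parameters $(\bar\theta,L_0)$ and the table with parameters $(2^{-t/2}\eta,2^{1-t})$.
\end{itemize}
By Lemma \ref{lem:summaries}, and since $2^j\le K_j$, the expected number of bits spent on $z_{j,a}$ is at most
\begin{equation*}
CL_jK_j^{3p}+CK_j^{3p}\eta^{-p}\le CK_j^{3p+1}\eta^{-p}.
\end{equation*}
The expected number spent on $y_w$ is at most
\begin{equation*}
Cn^{p+1}+C2^{-tp/2}\eta^{-p}\le C2^{-t}\eta^{-p},
\end{equation*}
because $p>2$ and $2^{-t}\eta^{-p}\ge2^{n(p-1)}$. By Lemma \ref{lem:hierarchy}(1) and \eqref{eq:mu}, the total is at most $C\mu_0\eta^{-p}$.

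Every table used has $b/\theta\le\eta^{-4}$. Reading it at $i$ therefore requires at most $4pn+2\le L_0$ bits of $\sigma_i$.

\smallskip
\emph{Step 2: a sparse approximation.} Fix $e=uv\in E''$. Let $D'$ be obtained from \eqref{eq:D} by dropping the terms of height less than $-n$. From now on, sums over $w$ run over the remaining terms, of which there are at most $2n$. We have $\|D_e-D'\|_p\le4\eta$ and $\|D'\|_p\le3$. By Lemma \ref{lem:exp}(1),
\begin{equation}\label{eq:drop}
\Ex\,\big|Y_e-\chi(\|\hat D'\|_\infty)\big|^2\le\Ex\,\|\hat D_e-\hat D'\|_\infty^2\le C\eta^2 .
\end{equation}
Define vectors in $\R^r$ by $S_j=0$ for $j\ge j(e)$ and
\begin{align}
S_j&:=[S_{j+1}]_{\theta_j}+[\hat z_{j,u_j}]_{\theta_j}-[\hat z_{j,v_j}]_{\theta_j}\qquad(j<j(e)),\label{eq:S}\\
S&:=S_0+\sum\pm[\hat y_w]_{\bar\theta}.\notag
\end{align}
Since $4\theta_{j+1}\le\theta_j/8$, downward induction based on \eqref{eq:T} gives
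\begin{equation}\label{eq:approx}
\|S_j-\hat T_j\|_\infty\le4\theta_j\quad(j\ge0),\qquad\qquad
\|S-\hat D'\|_\infty\le4\theta_0+2n\bar\theta\le\tfrac14 .
\end{equation}
For $j<j(e)$, let $A_j$ be the set of coordinates at which one of $\hat T_{j+1}$, $\hat z_{j,u_j}$, $\hat z_{j,v_j}$ has modulus at least $\theta_j/2$. For $j\ge j(e)$ let $A_j=\emptyset$. Let $A$ consist of $A_0$, $A_J$ and the coordinates at which one of the vectors $\hat y_w$ has modulus at least $\bar\theta$. By \eqref{eq:S} and \eqref{eq:approx},
\begin{equation*}
\supp S_j\subseteq A_j,\qquad\supp S\cup\supp S_J\subseteq A .
\end{equation*}
Lemma \ref{lem:exp}(2) gives $\Ex|A_j|\le CK_j^{3p}$, and hence $\Ex|A|\le C\eta^{-6p}$.

Let $\Omega$ be the event that the labels of the elements of $A_j$ have distinct prefixes of length $L_j$, for every $j$, and that the labels of the elements of $A$ have distinct prefixes of length $L_0$. Whether $i$ belongs to one of these sets depends only on $\xi_i$. So the expected number of pairs in each set is at most the square of its expected size. As the labels are independent of $\xi$,
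\begin{equation}\label{eq:fail}
\Pb(\Omega^c)\le\sum_{j\ge0}CK_j^{6p}\,2^{-L_j}+C\eta^{-12p}\,2^{-L_0}\le C\eta^2 .
\end{equation}

\smallskip
\emph{Step 3: the map $\Psi_n$.} We now describe a computation that uses only the string. On strings that are not of the form in Step 1, we set $\Psi_n=0$.

Define $P_j\in\R^{\{0,1\}^{L_j}}$ by downward recursion. Put $P_j=0$ for $j\ge j(e)$. For $j<j(e)$, fold $[P_{j+1}]_{\theta_j}$ to length $L_j$, add the list of $z_{j,u_j}$ and subtract the list of $z_{j,v_j}$. Let $P$ be the sum of $P_0$ and the signed lists of the pieces $y_w$. Let $P^*$ be $P_J$ folded to length $L_0$.

Call $\tau\in\{0,1\}^{L_0}$ a \emph{candidate} if $|P(\tau)|\ge1/2$. By \eqref{eq:T},
\begin{equation}\label{eq:Dprime}
D'=T_J+\sum_{j<\min\{J,j(e)\}}(z_{j,u_j}-z_{j,v_j})+\sum\pm y_w ,
\end{equation}
and the string contains a table for each piece on the right. Read these tables as if $\tau$ were the beginning of a label. The \emph{value} of $\tau$ is $P^*(\tau)$ plus the sum of the readings, with the signs of \eqref{eq:Dprime}. Finally, $\Psi_n(\mathbf w_n)_e$ is $\chi$ applied to the largest modulus of the value of a candidate. It is zero if there are no candidates.

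\smallskip
\emph{Step 4: the error.} If the coordinates in the support of a vector $x$ have labels with distinct prefixes of length $L$, then $[\Pi_Lx]_\theta=\Pi_L[x]_\theta$. On $\Omega$, downward induction therefore gives $P_j=\Pi_{L_j}S_j$ for all $j$. Consequently $P=\Pi_{L_0}S$ and $P^*=\Pi_{L_0}S_J$.

Thus, on $\Omega$, the candidates are exactly the prefixes of the labels of the coordinates in $I_0:=\{i:|S_i|\ge1/2\}$. At the candidate that corresponds to $i$, the vector $P^*$ takes the value $(S_J)_i$, which is within $4\eta$ of $(\hat T_J)_i$. By \eqref{eq:approx},
\begin{equation*}
\{i:|\hat D'_i|\ge1\}\subseteq I_0\subseteq I:=\{i:|\hat D'_i|\ge1/4\}.
\end{equation*}
For every coordinate $i$, let $\zeta_i$ be the signed sum of the errors made in reading at $i$ the tables of the pieces in \eqref{eq:Dprime}. The function $\chi$ is $1$-Lipschitz and vanishes on $[0,1]$. Hence, on $\Omega$,
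\begin{equation}\label{eq:err}
\big|\Psi_n(\mathbf w_n)_e-\chi(\|\hat D'\|_\infty)\big|^2\le\sum_{i\in I}\big(4\eta+|\zeta_i|\big)^2 .
\end{equation}
By \eqref{eq:reading} and Minkowski's inequality,
\begin{equation*}
\Ex[\zeta_i^2\,|\,\xi_i]^{1/2}\le C\Big(\sum_{j\ge0}2^{-j}\eta+\sum_{t\ge1}2^{-t/2}\eta\Big)\le C\eta .
\end{equation*}
The event $i\in I$ depends only on $\xi_i$, and $\Ex|I|\le12^p$ by Lemma \ref{lem:exp}(2). So the right-hand side of \eqref{eq:err} has expectation at most $C\eta^2$. Outside $\Omega$, the left-hand side is at most one. The lemma now follows from \eqref{eq:fail} and \eqref{eq:drop}.
\end{proof}

\subsection{Averaging}
It remains to pass from $Y_e$ to its mean. We take many samples at low accuracy and few at high accuracy.

\begin{proof}[Proof of Proposition \ref{prop:onescale}]
Since $\Yc\subseteq[0,1]^{E''}$, there is nothing to prove if $k<2^p\mu_0$. Otherwise, let $M\ge1$ be the largest integer with $\mu_02^{Mp}\le k$.

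Fix a $1$-Lipschitz map $F$. Put $Z^{(0)}=0$ and $Z^{(n)}=\Psi_n(\mathbf w_n)$. If $Z^{(n)}$ and $Z^{(n-1)}$ are formed with the same $\xi$ and the same labels, Lemma \ref{lem:decode} gives $\Ex|Z^{(n)}_e-Z^{(n-1)}_e|^2\le C4^{-n}$. For $n=1,\dots,M$, let $X^{(n)}$ be the average of
\begin{equation*}
R_n:=\big\lceil2^{(M-n)(p+2)/2}\big\rceil
\end{equation*}
copies of $Z^{(n)}-Z^{(n-1)}$, where all the copies are independent. Put $X=\sum_nX^{(n)}$. Then $\Ex X_e=\Ex Z^{(M)}_e$, and by \eqref{eq:g} this is within $C2^{-M}$ of $g(\|D_e\|_p^p)$. As $p>2$,
\begin{equation*}
\operatorname{Var}X_e\le C\sum_{n=1}^M\frac{4^{-n}}{R_n}\le C4^{-M}\sum_{n=1}^M2^{-(M-n)(p-2)/2}\le C4^{-M}.
\end{equation*}
The vector $X$ is a function, independent of $F$, of the concatenation of all the strings used. The expected length of this concatenation is at most
\begin{equation*}
C\mu_0\sum_{n=1}^MR_n2^{np}\le C\mu_02^{Mp}\sum_{n=1}^M2^{-(M-n)(p-2)/2}\le Ck .
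\end{equation*}
By Markov's inequality, there is an outcome in which the concatenation has length at most $Ck$ and $X$ is within Euclidean distance $C2^{-M}\sqrt k$ of $(g(\|D_e\|_p^p))_{e\in E''}$.

Since $F$ was arbitrary, the image of $\Yc$ under the entrywise map $g$ is covered by at most $2^{Ck+1}$ Euclidean balls of radius $C2^{-M}\sqrt k$. Each of these balls has volume at most $(C2^{-M})^k$. Finally, $g'$ is bounded below on $[0,1]$ and $2^{-M}\le2(\mu_0/k)^{1/p}$, so the claimed bound follows.
\end{proof}

\section{Volume of the cone of edge energies (proof of Theorem \ref{thm:volume})}\label{sec:volume}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Call $\Xc$ the set in the statement. Choose one node in each connected component of $\Gc$, and join the chosen nodes by auxiliary edges of length one. Give each $e\in E$ the length $\ell_e$, and let $d$ be the resulting shortest path metric.

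If $x\in\Xc$, then $\ell_e^px_e=\|F(u)-F(v)\|_p^p$ for all $e=uv\in E$ and some $F:V\to\ell_p^r$. Translating $F$ on each component, we may assume that it vanishes at the chosen nodes. Then $F$ is $1$-Lipschitz for $d$.

Let $E_s=\{e\in E:2^{s-1}<\ell_e\le2^s\}$. Apply Proposition \ref{prop:onescale} to $E_s$, then to the edges of $E_s$ that were not selected, and so on. This partitions $E_s$ into nonempty sets $E_{s,1},E_{s,2},\dots$, with cardinalities $k_{s,i}\le2^{1-i}|E_s|$. For $e\in E_s$ we have $(2^s/\ell_e)^p\le2^p$. The projection of $\Xc$ onto the coordinates in $E_{s,i}$ therefore has volume at most $(C(\mu_s/k_{s,i})^{1/p})^{k_{s,i}}$. Since $\Xc$ is contained in the product of its projections,
\begin{equation*}
\vol(\Xc)^{p/m}\le C\prod_{s,i}\Big(\frac{\mu_s}{k_{s,i}}\Big)^{k_{s,i}/m}
=C\;2^{\sum_{s,i}i\,k_{s,i}/m}\prod_{s,i}\Big(\frac{2^{-i}\mu_s}{k_{s,i}}\Big)^{k_{s,i}/m}.
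\end{equation*}
Here $\sum_{s,i}i\,k_{s,i}\le m\sum_{i\ge1}i\,2^{1-i}=4m$. By the weighted arithmetic--geometric mean inequality and Lemma \ref{lem:nets}, the last product is at most
\begin{equation*}
\frac1m\sum_{s,i}2^{-i}\mu_s\le\frac{9N}{m}.
\end{equation*}
Hence $\vol(\Xc)^{p/m}\le CN/m$, as required.
\end{proof}

\section{Removing edges from generic graphs (proofs of Theorem \ref{thm:sparsifier} and Corollary \ref{cor:spectrum})}\label{sec:removal}

For a nonempty set $E'\subseteq E$, consider the compact convex set
\begin{equation*}
B(E'):=\Big\{(\omega_e\varphi_e)_{e\in E'}\;:\;\varphi\in\Cc_p(E'),\ \sum_{e\in E'}\omega_e\varphi_e\le1\Big\}.
\end{equation*}
We shall use the Rogers--Shephard inequality \cite{RS}, which states that every compact convex set $B\subseteq\R^k$ satisfies $\vol(B-B)\le\binom{2k}{k}\vol(B)\le4^k\vol(B)$. Below, $C_0$ is the constant of Theorem \ref{thm:volume}.

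\begin{lemma}\label{lem:simplex}
If $|E'|=k$, then $\vol\big(kB(E')-kB(E')\big)\le\big(32\,C_0(N/k)^{1/p}\big)^k$.
\end{lemma}

\begin{proof}
A point $x\in kB(E')$ lies in the box $\prod_e[0,a_e]$, where $a_e=\lfloor x_e\rfloor+1$. The $a_e$ are positive integers with sum at most $2k$. There are $\binom{2k}{k}\le4^k$ such boxes, and each has volume at most $2^k$. Apply Theorem \ref{thm:volume} to the graph $(V,E')$ with $\ell_e^p=a_e/\omega_e$. It shows that $kB(E')$ occupies a fraction at most $(C_0(N/k)^{1/p})^k$ of each box. Hence $\vol(kB(E'))\le(8C_0(N/k)^{1/p})^k$, and we conclude by the Rogers--Shephard inequality.
\end{proof}

\begin{lemma}\label{lem:step}
A weighted graph with $N$ nodes and $m\ge1$ edges has a $(p,\delta)$-sparsifier of size at most $3m/4$, where $\delta=512\,C_0(N/m)^{1/p}$.
\end{lemma}

\begin{proof}
Put $\Delta=B(E)-B(E)$ and
\begin{equation*}
Q:=\big\{x\in[-1,1]^E:\ \langle x,b\rangle\le\delta\quad\forall b\in\Delta\big\}.
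\end{equation*}
The set $Q$ is compact, convex and symmetric. If $\Ec_{p,\omega}(f)=1$, then the vector $(\omega_{uv}|f(u)-f(v)|^p)_{uv\in E}$ and its opposite belong to $\Delta$. Hence, for every $x\in Q$, the weights $\omega'_e=(1+x_e)\omega_e$ form a $(p,\delta)$-sparsifier. It is enough to find $x\in Q$ with more than $m/2$ entries of modulus one, since then $x$ or $-x$ has at least $m/4$ entries equal to $-1$.

Suppose that there is no such point. Then every $x\in Q$ has at least $k:=\lceil m/2\rceil$ entries in $(-1,1)$. Take any $z\in[-1,1]^E$, and let $x$ maximize $\langle z,\cdot\rangle$ on $Q$. The origin satisfies all the constraints strictly, so the Karush--Kuhn--Tucker conditions apply. They give
\begin{equation*}
z=tb+c,\qquad t\ge0,\quad b\in\Delta,\quad t\langle x,b\rangle=t\delta,
\end{equation*}
where $c$ lies in the normal cone of the cube at $x$. That is, $c_ex_e\ge0$ for all $e$, and $c_e=0$ whenever $|x_e|<1$. It follows that $t\delta\le\langle z,x\rangle\le m\le2k$.

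Let $E'$ be a set of $k$ edges with $|x_e|<1$. Restriction to $E'$ maps $B(E)$ into $B(E')$, and so
\begin{equation}\label{eq:event}
z|_{E'}=t\,b|_{E'}\in\frac2\delta\big(kB(E')-kB(E')\big).
\end{equation}
We have shown that every $z\in[-1,1]^E$ satisfies \eqref{eq:event} for some $E'$ of cardinality $k$.

Now fix $E'$ and let $z$ be uniform in the cube. By Lemma \ref{lem:simplex}, and since $k\ge m/2$, the probability that $z|_{E'}$ belongs to the set in \eqref{eq:event} is at most
\begin{equation*}
2^{-k}\Big(\frac2\delta\Big)^k\big(64\,C_0(N/m)^{1/p}\big)^k=8^{-k}.
\end{equation*}
There are at most $2^m\le4^k$ sets $E'$. The total probability is thus at most $2^{-k}<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparsifier}]
Apply Lemma \ref{lem:step} repeatedly, discarding the edges of weight zero after each step, as long as more than $C_pN\varepsilon^{-p}$ edges remain. Let $m_i$ be the number of edges before the $i$-th step and $\delta_i=512\,C_0(N/m_i)^{1/p}$. Since $m_{i+1}\le3m_i/4$,
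\begin{equation*}
\sum_i\delta_i\le\frac{512\,C_0\,C_p^{-1/p}}{1-(3/4)^{1/p}}\;\varepsilon\le\frac\varepsilon2
\end{equation*}
if $C_p$ is large enough. Then $\prod_i(1-\delta_i)\ge1-\varepsilon$ and $\prod_i(1+\delta_i)\le\exp(\varepsilon/2)\le1+\varepsilon$. The final weights $\omega'$ are therefore a $(p,\varepsilon)$-sparsifier of the required size.

Let now $1\le q<p$. For $a,b\in\R$, the integral $\int_0^{2\pi}|\cos(ta+\vartheta)-\cos(tb+\vartheta)|^p\,d\vartheta$ is a constant multiple of $|\sin(t(a-b)/2)|^p$. The latter function is integrable against $t^{-1-q}\,dt$ on $(0,\infty)$. By scaling, there is a constant $c_{p,q}>0$ such that
\begin{equation*}
\Ec_{q,\omega}(f)=c_{p,q}\int_0^\infty\!\!\int_0^{2\pi}\Ec_{p,\omega}\big(\cos(tf+\vartheta)\big)\,d\vartheta\,\frac{dt}{t^{1+q}},
\end{equation*}
and the same identity holds for $\omega'$. Integrating the inequalities for the $p$-energy, we find that $\omega'$ is a $(q,\varepsilon)$-sparsifier.
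\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
The numerator of $\Rc_{\Hc_q}(f)-\kappa_*$ is the sum of $\Ec_{q,\omega}(f)$ and of the nonnegative term $\sum_u(\kappa_u-\kappa_*\varrho_u)|f(u)|^q$. Hence
\begin{equation*}
(1-\varepsilon)\big(\Rc_{\Hc_q}(f)-\kappa_*\big)\le\Rc_{\Hc'_q}(f)-\kappa_*\le(1+\varepsilon)\big(\Rc_{\Hc_q}(f)-\kappa_*\big)
\end{equation*}
for all $f\ne0$. The families $\mathcal F_k$ do not depend on the weights, so these inequalities pass to the values \eqref{eq:minmax}.
\end{proof}

\begin{remark}
The existence of $(p,\varepsilon)$-sparsifiers of size $O_p(N\varepsilon^{-p})$ extends to signed graphs, whose energy is $\sum_{uv}\omega_{uv}|f(u)-s_{uv}f(v)|^p$ with $s_{uv}=\pm1$. Orient each edge arbitrarily, and replace $uv$ by the edge joining $(u,1)$ to $(v,s_{uv})$ in $V\times\{\pm1\}$. Then apply Theorem \ref{thm:sparsifier} to this graph, and restrict to the functions $(u,s)\mapsto sf(u)$.
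\end{remark}

\section{Optimality on the complete graph (proof of Theorem \ref{thm:lower})}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By scaling, we may take $\omega\equiv1/(N-1)$. Let $\omega'$ be a $(p,\varepsilon)$-sparsifier and fix a node $u$. Put $A=\{v:\omega'_{uv}>0\}$ and $a=|A|$. It suffices to show that
\begin{equation*}
a\le\frac{N-1}2\quad\Longrightarrow\quad a\ge\big(4(2^p+1)\varepsilon\big)^{-p},
\end{equation*}
since the theorem then follows by summing over $u$.

Testing with the indicator function $\mathbf 1_u$ gives $\sum_v\omega'_{uv}\ge1-\varepsilon\ge3/4$. In particular $a\ge1$. Put
\begin{equation*}
t=a^{-1/p},\qquad f_\pm=\mathbf 1_u\mp t\,\mathbf 1_A,\qquad b=(1+t)^p-(1-t)^p\ge2t .
\end{equation*}
The energies of $f_+$ and $f_-$ differ only on the edges from $u$ to $A$. If $a\le(N-1)/2$, we get
\begin{equation*}
\Ec_{p,\omega'}(f_+)-\Ec_{p,\omega'}(f_-)\ge\frac{3b}4,\qquad
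\Ec_{p,\omega}(f_+)-\Ec_{p,\omega}(f_-)=\frac{ab}{N-1}\le\frac b2 .
\end{equation*}
On the other hand, $\Ec_{p,\omega}(f_\pm)\le2^p+at^p=2^p+1$. Since $\omega'$ is a sparsifier, the two differences above are within $2\varepsilon(2^p+1)$ of each other. Thus $t/2\le b/4\le2\varepsilon(2^p+1)$, which is the required bound on $a$.
\end{proof}

\appendix

\section{A technical lemma}

We record here the standard facts on exponential rescaling used in Section \ref{sec:descr}.

\begin{lemma}\label{lem:exp}
Let $p>2$, $z\in\R^r$ and $\hat z_i=z_i\xi_i^{-1/p}$, where the $\xi_i$ are independent exponential variables of mean one. For every $\theta>0$:
\begin{enumerate}
\item $\Pb(\|\hat z\|_\infty\le\theta)=\exp(-\|z\|_p^p/\theta^p)$, and $\Ex\|\hat z\|_\infty^2=\Gamma(1-2/p)\,\|z\|_p^2$;
\item $\Ex\,\big|\{i:|\hat z_i|\ge\theta\}\big|\le\|z\|_p^p/\theta^p$;
\item $\Ex\sum_{i:\,|\hat z_i|\ge\theta}\hat z_i^2\le\frac p{p-2}\,\|z\|_p^p\,\theta^{2-p}$.
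\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Pb(|\hat z_i|\le\theta)=\exp(-|z_i|^p/\theta^p)$. Multiplying over $i$ gives the first formula in (1). It shows that $\|\hat z\|_\infty$ has the law of $\|z\|_p\,\xi_1^{-1/p}$, which gives the second. Next, $\Pb(|\hat z_i|\ge\theta)\le|z_i|^p/\theta^p$, and (2) follows by summation. Finally, the contribution of the index $i$ to (3) is
\begin{equation*}
\theta^2\,\Pb(|\hat z_i|\ge\theta)+\int_\theta^\infty2\tau\,\Pb(|\hat z_i|>\tau)\,d\tau
\le\Big(1+\frac2{p-2}\Big)|z_i|^p\,\theta^{2-p}.\qedhere
\end{equation*}
\end{proof}

\end{document}
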